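\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\du}{\,{\rm d}\mu}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}

\title[Weyl's law for the volume spectrum]{Weyl's law for the volume spectrum of $RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Gromov's Weyl law for the min-max widths of hypersurfaces on every compact $RCD(K,N)$ space of essential dimension $n\ge2$, collapsed or not. As a step, we show that on such a space every ball of radius $r$ has measure at most $Cr^n$.
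\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The volume spectrum of a closed Riemannian manifold $M^n$ is the sequence of min-max values $\omega_p(M)$ of area over $p$-parameter sweepouts by hypersurfaces. Gromov introduced it as a nonlinear counterpart of the Laplace spectrum and conjectured \cite[\S8.4]{gro03} that
\begin{equation}\label{smooth}
\lim_{p\to\infty}\omega_p(M)\,p^{-1/n}=a_n\,{\rm vol}(M)^{\frac{n-1}{n}}
\end{equation}
for a dimensional constant $a_n>0$. Liokumovich, Marques and Neves \cite{lmn18} proved this, after Gromov and Guth \cite{guth09} had found the order of growth. The formula is the basis of the generic density and equidistribution theorems for minimal hypersurfaces \cite{imn18,mns19}.

The law has since been extended to $1$-cycles \cite{gl25,sta24}, very recently to cycles of all dimensions \cite{w26}, and to anisotropic area in codimension one \cite{dh26}. All these results concern smooth manifolds. Their starting point is that a small ball is almost isometric to a flat one through a bi-Lipschitz chart.

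This paper settles the problem for singular spaces with Ricci curvature bounded below. Let $(X,d,\mu)$ be a compact $RCD(K,N)$ space with $N<\infty$. The class contains Alexandrov spaces and all measured Gromov--Hausdorff limits of closed manifolds with bounded dimension and diameter and a uniform lower Ricci bound. Such a space has an \emph{essential dimension} $n\le N$, and the density
\begin{equation}\label{density}
\theta(x):=\lim_{r\to0}\frac{\mu(B_r(x))}{b_nr^n}
\end{equation}
exists in $(0,\infty)$ almost everywhere, where $b_n$ is the volume of the unit ball $B^n\subset\R^n$. The widths $\omega_p(X)$ are defined with sets of finite perimeter (Definition \ref{defwidth}). Our main result is the following.

\begin{thm}\label{main}
Let $(X,d,\mu)$ be a compact $RCD(K,N)$ space of essential dimension $n\ge2$. Then
\begin{equation}\label{weyl}
\lim_{p\to\infty}\omega_p(X)\,p^{-1/n}=a_n\Big(\int_X\theta^{\frac1{n-1}}\du\Big)^{\frac{n-1}{n}}\in(0,\infty),
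\end{equation}
where $a_n$ is the constant in \eqref{smooth}.
\end{thm}

If $\mu=\mathscr H^n$, then $\theta=1$ almost everywhere, and the formula takes its classical form.

\begin{cor}
Let $X$ be a compact Alexandrov space, or a compact noncollapsed Ricci limit space, of dimension $n\ge2$. Then
$$\lim_{p\to\infty}\omega_p(X)\,p^{-1/n}=a_n\,\mathscr H^n(X)^{\frac{n-1}{n}}.$$
\end{cor}

Theorem \ref{main} has no noncollapsing hypothesis, and this distinguishes it from the linear theory. Weyl's law for eigenvalues on $RCD$ spaces was proved by Zhang--Zhu \cite{zz19} and by Ambrosio--Honda--Tewodrose \cite{aht18} under a uniform integrability condition on $r^n/\mu(B_r(x))$. Some condition is necessary: Dai--Honda--Pan--Wei \cite{dhpw23} found compact Ricci limit spaces with $n=2$ whose counting function grows like $\lambda\log\lambda$, or like a higher power of $\lambda$. Formula \eqref{weyl} holds on these spaces too. In particular, the growth rate of the volume spectrum determines the essential dimension.

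We take our strategy from \cite{zz19}. There the parametrix of the smooth theory is replaced by a blow-up at almost every point, together with a scale-invariant bound which makes the remaining set of small measure negligible. For widths, the bound that is needed is an \emph{upper} bound for $\mu(B_r(x))/r^n$. We prove that it always holds, again by blowing up heat kernels at regular points.

\begin{thm}\label{ahlfors}
Let $(X,d,\mu)$ be a compact $RCD(K,N)$ space of essential dimension $n\ge1$. There is a constant $C$, depending on $(X,d,\mu)$, such that
$$\mu(B_r(x))\le Cr^n\qquad\text{for every }x\in X\text{ and every }r>0.$$
In particular, $\theta$ is bounded.
\end{thm}

For $n=N$ this follows from the Bishop inequality. To our knowledge it is new in the collapsed case.

A second difficulty has no analogue for the heat trace. Almost isometric charts of $X$ are available only on measurable sets, which may have empty interior, and a hypersurface transplanted from $\R^n$ may lie entirely outside them. We therefore first replace an almost optimal Euclidean sweepout by a discrete family whose boundaries lie in one periodic hypersurface. A single translation then works for the whole family.

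\begin{exam}
For $\alpha\ge0$, the cube $[0,1]^n$ with the measure $x_1^\alpha\mathscr L^n$ is an $RCD(0,n+\alpha)$ space. The limit in \eqref{weyl} equals $a_n\big(1+\frac{\alpha n}{n-1}\big)^{-\frac{n-1}{n}}$. Thus the limit depends on the weight, whereas the leading term for the eigenvalues does not.
\end{exam}

\begin{rem}
(1) We treat only codimension one, where perimeter provides a notion of area on every $RCD$ space.

(2) Several tools are borrowed. In Section 3 we use the semigroup commutator of Ambrosio--Trevisan \cite{at14}, the entropy formula of Perelman and Ni \cite{ni04}, and a base-point estimate for the entropy modelled on Bamler's \cite{bam20}. In Section 4, the Lusternik--Schnirelmann inequality and the plan of transplanting a Euclidean sweepout come from \cite{gro03,guth09,lmn18}. Interpolating between cycles one small piece at a time goes back to Almgren and Pitts; compare also the localized families of \cite{gl25}.
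\end{rem}

\subsubsection*{Organization of the paper}
Section 2 lists the known facts that we use and defines the widths. Theorem \ref{ahlfors} is proved in Section 3 and Theorem \ref{main} in Section 4. The appendix contains a replacement lemma for sets of finite perimeter in a Euclidean ball.

\section{Preliminaries}

Throughout, $(X,d,\mu)$ is a compact $RCD(K,N)$ space with full support which is not a point, and we assume $K\le0$. Constants $C$ may depend on $(X,d,\mu)$. We write $B_r(A)$ for the open $r$-neighborhood of a set $A$, and $\lip f$ for the pointwise Lipschitz constant of $f$.

\subsection{Structure of $RCD(K,N)$ spaces}

The Bishop--Gromov inequality gives $\mu(B_R(x))\le C(R/r)^N\mu(B_r(x))$ for $r\le R$, and it shows that metric spheres are $\mu$-null. We also use the structure theory of \cite{mn19,bs20}, in the form summarized in \cite[\S4]{zz19} and \cite[\S4]{aht18}.

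\begin{thm}\label{structure}
There are an integer $n\in[1,N]$ and a Borel set $\mathcal R$ of full measure with the following properties.

{\rm(i)} For $x\in\mathcal R$ the limit \eqref{density} exists in $(0,\infty)$, and $(X,r^{-1}d,\theta(x)^{-1}r^{-n}\mu,x)$ converges to $(\R^n,|\cdot|,\mathscr L^n,0)$ in the pointed measured Gromov--Hausdorff (pmGH) sense as $r\to0$.

{\rm(ii)} We have $\mu=\theta\mathscr H^n|_{\mathcal R}$. For every $\gamma>0$, almost all of $\mathcal R$ is covered by countably many Borel sets which are $(1+\gamma)$-bi-Lipschitz to subsets of $\R^n$.
\end{thm}

The tangent module has dimension $n$ \cite{gp22}. We denote its metric tensor by $g$, and use the calculus of \cite{gig18}. A \emph{test function} is a Lipschitz function $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. Smooth functions of test functions are test functions, and the Hessian obeys the chain rule. For test functions $f,u,w$ we have $|\nabla f|^2\in W^{1,2}$ and
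\begin{equation}\label{hess}
2\int\Hess f(\nabla u,\nabla w)\du=\int\big(\Delta f\,\nabla u\cdot\nabla w-\Delta u\,\nabla f\cdot\nabla w-\Delta w\,\nabla f\cdot\nabla u\big)\du.
\end{equation}
If $w\ge0$, we also have the Bochner inequality
\begin{equation}\label{bochner}
\int\Big(\frac12|\nabla f|^2\Delta w-w\,\nabla f\cdot\nabla\Delta f\Big)\du\ge\int w\big(|\Hess f|^2+K|\nabla f|^2\big)\du.
\end{equation}
The case $w=1$ and the spectral gap give
\begin{equation}\label{cz}
\|\Hess f\|_2\le C\|\Delta f\|_2,\qquad f\in D(\Delta).
\end{equation}

\subsection{Heat kernels}

Let $P_t$ be the heat semigroup and $H_t(x,y)=\sum_ie^{-\lambda_it}\phi_i(x)\phi_i(y)$ its kernel. For $t>0$ this series and its time derivatives converge in the Lipschitz norm. Put
$$G_t(x,y):=\mu(B_{\sqrt t}(x))^{-1}e^{-d^2(x,y)/5t}.$$
For $0<t\le2$, by \cite{jlz16} and \cite{dav97},
\begin{gather}
H_t(x,\cdot)+\sqrt t\,|\nabla H_t(x,\cdot)|+t\,|\Delta H_t(x,\cdot)|\le CG_t(x,\cdot),\label{upperH}\\
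H_t(x,y)\ge C^{-1}\mu(B_{\sqrt t}(x))^{-1}e^{-d^2(x,y)/3t}.\label{lowerH}
\end{gather}
By the doubling property, for each $a\ge0$,
\begin{equation}\label{moment}
\int_X\big(1+d(x,y)/\sqrt t\big)^a\big(G_t(x,y)+G_t(y,x)\big)\du(y)\le C_a.
\end{equation}

Set
$$q_s(y):=H_{2s}(y,y),\qquad g_s:=\sum_ie^{-2\lambda_is}\,\nabla\phi_i\otimes\nabla\phi_i.$$
Heat kernels converge locally uniformly under pmGH convergence (\cite[Theorem 3.3]{aht18}; see also \cite[\S3]{zz19}). Hence Theorem \ref{structure}(i) yields
\begin{equation}\label{blowup}
\lim_{s\to0}\ \sup_{y\in B_{R\sqrt s}(z)}\big|(8\pi s)^{n/2}q_s(y)-\theta(z)^{-1}\big|=0,\qquad z\in\mathcal R,\ R>0.
\end{equation}
By \cite[Theorem 5.10]{ahpt21}, the tensors $s\,\mu(B_{\sqrt s}(\cdot))\,g_s$ converge in $L^2$ to $\frac14b_n(8\pi)^{-n/2}g$. Together with \eqref{lowerH} and \eqref{blowup}, this gives
\begin{equation}\label{pullback}
4s\,g_s/q_s\to g\quad\text{in }L^2\text{ as }s\to0.
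\end{equation}

\subsection{Perimeter and widths}

For an open set $U\subset X$ and $f\in L^1(U)$, the total variation $|Df|(U)$ is the infimum of $\liminf_j\int_U\lip f_j\du$ over all locally Lipschitz $f_j\to f$ in $L^1_{\rm loc}(U)$. It is lower semicontinuous in $f$, and when finite it extends to a Borel measure on $U$ \cite{mir03}. Bishop--Gromov implies
\begin{equation}\label{ballper}
|D1_{B_r(x)}|(X)\le C\mu(B_r(x))/r,\qquad 0<r\le1.
\end{equation}

We identify a subset $E\subset U$ with the function $e=2\cdot1_E-1$. Let $\cS(U)\subset L^1(U)$ be the set of functions with values $\pm1$, and put
$$\Per(e;\cdot):=\tfrac12|De|,\qquad\cK_L(U):=\{e\in\cS(U):\Per(e;U)\le L\}.$$
The set $\cK_L(U)$ is compact. The involution $e\mapsto-e$ exchanges a set with its complement, so the quotient by it is a space of boundaries mod $2$.

For a metrizable space $A$ with a free involution, let $\xi\in\check H^1(A/\pm;\mathbb Z_2)$ be the class of the double cover. Put $\ind A:=\sup\{p:\xi^p\ne0\}$ and $\ind\varnothing:=-1$. This is the index of \cite{fr77} minus one, and it has the following properties:
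\begin{itemize}
\item[(I1)] if there is an odd continuous map $A\to A'$, then $\ind A\le\ind A'$;
\item[(I2)] $1+\ind$ is subadditive on finite unions of closed invariant sets;
\item[(I3)] a compact symmetric subset of $L^1\setminus\{0\}$ has the same index as its $\delta$-neighborhood, for small $\delta$.
\end{itemize}

\begin{defn}\label{defwidth}
For $p\ge1$, the \emph{$p$-width} of a nonempty open set $U$ is
$$\omega_p(U):=\inf\{L:\ind\cK_L(U)\ge p\}.$$
A \emph{$p$-complex} is a finite $p$-dimensional simplicial complex $Y$ with a free simplicial involution and $\ind Y=p$. A \emph{$p$-sweepout} of $X$ is an odd continuous map $y\mapsto f_y$ from a $p$-complex to $\cS(X)$.
\end{defn}

By (I1), $\omega_p(X)\le\sup_y\Per(f_y;X)$ for every $p$-sweepout. We prove the upper bound in \eqref{weyl} by constructing $p$-sweepouts. So Theorem \ref{main} also holds if the widths are defined as an infimum over sweepouts.

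\begin{lem}[Lusternik--Schnirelmann inequality]\label{LS}
If $U_1,\dots,U_k\subset U$ are disjoint open sets and $q_1+\dots+q_k\le p$, then $\omega_p(U)\ge\sum_i\omega_{q_i}(U_i)$.
\end{lem}

\begin{proof}
Let $L_i<\omega_{q_i}(U_i)$ and $L=\sum L_i$. The closed sets $\{e\in\cK_L(U):\Per(e;U_i)\le L_i\}$ cover $\cK_L(U)$. The $i$-th one has index at most $q_i-1$, by restriction to $U_i$ and (I1). Thus $\ind\cK_L(U)\le p-1$ by (I2).
\end{proof}

\section{The measure of small balls}

In this section we prove Theorem \ref{ahlfors}. We compare the entropy of the heat kernel with $P_t\log\theta$ in two different ways, and the two inequalities together bound the entropy.

\subsection{An identity for the density}

On a weighted manifold the next identity is an integration by parts. For a related formula on $RCD$ spaces, under a lower bound on $\mu(B_r)/r^n$, see \cite{bghz23}.

\begin{prop}\label{logtheta}
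The functions $\psi_s:=-\log\big((8\pi s)^{n/2}q_s\big)$ converge weakly in $L^2(\mu)$ to $\log\theta$ as $s\to0$. Moreover,
\begin{equation}\label{ibp}
\int_X\log\theta\,\Delta f\du=\int_X\tr\Hess f\du,\qquad f\in D(\Delta).
\end{equation}
\end{prop}

\begin{proof}
Let $f$ be a finite linear combination of eigenfunctions and let $0<s\le1$.

\emph{Step 1: a commutator formula.} For $y\in X$ and $0<\tau\le s$, put
$$u=H_{2s-\tau}(y,\cdot),\qquad w=H_\tau(y,\cdot),\qquad A(y,\tau)=\int w\,\nabla f\cdot\nabla u\du.$$
Integration by parts and \eqref{hess} give
\begin{align*}
\partial_\tau A&=\int\big(\Delta w\,\nabla f\cdot\nabla u+\Delta u\,\nabla f\cdot\nabla w+w\,\Delta u\,\Delta f\big)\du\\
&=\int\big(-2\Hess f(\nabla u,\nabla w)+\Delta f\,(\nabla u\cdot\nabla w+w\Delta u)\big)\du.
\end{align*}
At $\tau=s$ we have $A(y,s)=-\frac12\int H_s(y,\cdot)^2\Delta f\du$. As $\tau\to0$,
$$A(\cdot,\tau)=\sum_ie^{-\lambda_i(2s-\tau)}\phi_i\,P_\tau(\nabla f\cdot\nabla\phi_i)\longrightarrow\tfrac12\nabla f\cdot\nabla q_s\quad\text{in }L^2.$$
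Integrate $\partial_\tau A$ over $(0,s)$, divide by $q_s(y)$, and integrate in $y$. Since $\int\nabla f\cdot\nabla\log q_s\du=\int\psi_s\Delta f\du$, we obtain
\begin{equation}\label{comm}
\int\psi_s\Delta f\du=\int\langle\Hess f,T_s\rangle\du+\iint k_s(y,z)\Delta f(z)\du(z)\du(y),
\end{equation}
where
\begin{align*}
T_s&:=4\int_0^s\!\!\int_X\nabla u\otimes\nabla w\,\frac{{\rm d}\mu(y)}{q_s(y)}\dd\tau,\\
k_s(y,\cdot)&:=-\frac1{q_s(y)}\Big(H_s(y,\cdot)^2+2\int_0^s(\nabla u\cdot\nabla w+w\Delta u)\dd\tau\Big).
\end{align*}

\emph{Step 2: uniform bounds.} Since $s\le2s-\tau\le2s$, the estimates \eqref{upperH} and \eqref{lowerH} give $u+\sqrt s\,|\nabla u|+s|\Delta u|\le Cq_s(y)$. Put
$$M_s(y,z):=G_s(y,z)+\int_0^s(s\tau)^{-1/2}G_\tau(y,z)\dd\tau.$$
Then $|k_s|\le CM_s$ and $|T_s|(z)\le C\int M_s(y,z)\du(y)$. The kernel $M_s$ satisfies \eqref{moment} with $t=s$, because $\int_0^s(s\tau)^{-1/2}\dd\tau=2$. Hence \eqref{comm} and \eqref{cz} imply
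$$\Big|\int\psi_s\Delta f\du\Big|\le C\|\Delta f\|_2.$$
The functions $\Delta f$ are dense among the $L^2$ functions of mean zero. So $\|\psi_s-c_s\|_2\le C$, where $c_s$ is the mean of $\psi_s$. By \eqref{blowup}, $\psi_s\to\log\theta$ almost everywhere, and this limit is finite. Fatou's lemma therefore shows that $c_s$ stays bounded as $s\to0$. Thus $\psi_s$ is bounded in $L^2$, and the first assertion follows.

\emph{Step 3: the limit.} We have $\int k_s(y,z)\du(z)=-1$, since $\int(\nabla u\cdot\nabla w+w\Delta u)\du=0$. The function $\Delta f$ is Lipschitz and has mean zero. So the last term of \eqref{comm} is $O(\sqrt s)$.

The eigenfunction expansion gives $\int\nabla u\otimes\nabla w\du(y)=g_s$ for every $\tau$. Hence
$$\Big|T_s-\frac{4s\,g_s}{q_s}\Big|(z)\le C\int_XM_s(y,z)\Big|1-\frac{q_s(y)}{q_s(z)}\Big|\du(y).$$
We have $q_s(y)/q_s(z)\le C(1+d(y,z)/\sqrt s)^N$. Thus the right side is bounded, and the region $d(y,z)\ge R\sqrt s$ contributes at most $C/R$. For $z\in\mathcal R$, the remaining region contributes $o(1)$ by \eqref{blowup}. Dominated convergence and \eqref{pullback} now give $T_s\to g$ in $L^2$. This proves \eqref{ibp} for our $f$. The general case follows by density and \eqref{cz}.
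\end{proof}

\subsection{Estimates of the entropy}

For $x\in X$ and $0<t\le1$, define
\begin{gather*}
S(x,t):=-\int_XH_t(x,y)\log H_t(x,y)\du(y),\\
E(x,t):=S(x,t)-\frac n2\log t,\qquad h(x,t):=P_t(\log\theta)(x).
\end{gather*}
By \eqref{upperH}--\eqref{moment},
\begin{equation}\label{entvol}
\Big|E(x,t)-\log\frac{\mu(B_{\sqrt t}(x))}{t^{n/2}}\Big|\le C,\qquad|E(x,t)-\psi_t(x)|\le C.
\end{equation}

\begin{lem}\label{first}
$E(x,t)\le h(x,t)+C$ for all $x\in X$ and $0<t\le1$.
\end{lem}

\begin{proof}
The reverse Poincar\'e inequality \cite[\S6]{ags14} gives, for bounded $\varphi$,
$$|\nabla P_\tau\varphi|^2\le\beta(\tau)P_\tau(\varphi^2),\qquad\beta(\tau):=\Big(2\int_0^\tau e^{2Kr}\dd r\Big)^{-1}.$$
For $\tau\le1$ we have $\beta(\tau)\le\frac1{2\tau}+C$.

Take a measurable orthonormal frame $V_1,\dots,V_n$ and put $\zeta_i(z,y)=V_i\cdot\nabla_zH_\tau(z,y)$. For almost every $z$ this function is continuous in $y$, by the eigenfunction expansion. Using a countable dense set of functions $\varphi$, we find that for almost every $z$,
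$$\Big(\int\zeta_i(z,y)\varphi(y)\du(y)\Big)^2\le\beta(\tau)\int\varphi(y)^2H_\tau(z,y)\du(y)\quad\text{for all }\varphi\in C(X).$$
Choose $\varphi=\zeta_i(z,\cdot)/H_\tau(z,\cdot)$ and sum over $i$. This gives
$$J_\tau(z):=\int_X\frac{|\nabla_zH_\tau(z,y)|^2}{H_\tau(z,y)}\du(y)\le\frac n{2\tau}+C.$$

For $v_\tau=H_\tau(\cdot,y)$ we have $\frac{\rm d}{{\rm d}\tau}P_{t-\tau}(-v_\tau\log v_\tau)=P_{t-\tau}(|\nabla v_\tau|^2/v_\tau)$. Integration in $y$ and in $\tau\in(s,t)$ yields
$$S(x,t)-P_{t-s}\big(S(\cdot,s)\big)(x)=\int_s^tP_{t-\tau}J_\tau(x)\dd\tau\le\frac n2\log\frac ts+C.$$
By \eqref{entvol}, it follows that $E(x,t)\le P_{t-s}\psi_s(x)+C$. Let $s\to0$. Then $H_{t-s}(x,\cdot)\to H_t(x,\cdot)$ in $L^2$, and Proposition \ref{logtheta} gives the claim.
\end{proof}

\begin{lem}\label{second}
$2h(x,t)\le E(x,t)+C$ for all $x\in X$ and $0<t\le1$.
\end{lem}

\begin{proof}
Fix $x$ and write $w=H_t(x,\cdot)=e^{-f}$. Both $w$ and $f$ are test functions. Put
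$$I(t):=\partial_tS(x,t)=\int w|\nabla f|^2\du.$$
By \eqref{upperH} and \eqref{lowerH}, $0\le tI\le C$. Since $\partial_tf=\Delta f-|\nabla f|^2$, inequality \eqref{bochner} gives
$$I'=\int\big(-|\nabla f|^2\Delta w+2w\nabla f\cdot\nabla\Delta f\big)\du\le-2\int w|\Hess f|^2\du-2KI.$$
Expanding $|\Hess f-g/2t|^2\ge0$ and using $|g|^2=n$, we get
$$|\Hess f|^2\ge\frac1t\tr\Hess f-\frac n{4t^2}.$$
Next, $\Hess w=w(\nabla f\otimes\nabla f-\Hess f)$, so \eqref{ibp} gives
$$\partial_th=\int\log\theta\,\Delta w\du=I-\int w\tr\Hess f\du.$$
Combining these relations, we obtain $tI'\le-2(I-\partial_th)+\frac n{2t}+C$. Since $\partial_tE=I-\frac n{2t}$, this says that
$$\partial_t\,(tI+E-2h)\le C.$$
Integrate from $t$ to $1$. The functions $tI$, $E(\cdot,1)$ and $h(\cdot,1)$ are bounded uniformly in $x$, the last one because $\log\theta\in L^2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ahlfors}]
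Lemmas \ref{first} and \ref{second} give $2E\le2h+C\le E+C$, so $E\le C$. By \eqref{entvol}, this is the assertion for $r\le1$. For $r>1$ it holds because $\mu(X)<\infty$.
\end{proof}

\section{Weyl's law for the volume spectrum}

From now on $n\ge2$. By Theorem \ref{ahlfors}, the measure $\nu:=\theta^{1/(n-1)}\mu$ is finite. If $\mu$ is multiplied by a constant, both sides of \eqref{weyl} are multiplied by that constant. So we assume $\nu(X)=1$.

\subsection{The cost of an exceptional set}

The next lemma plays the role that uniform integrability plays in \cite{zz19}. It completes a discrete family, given on an open set, to a sweepout of $X$.

\begin{lem}\label{glue}
Let $Y$ be a $p$-complex, let $U\subset X$ be open, and let $v\mapsto e_v\in\cS(U)$ be an odd map on the vertices of $Y$. For each simplex $\tau$, let $A_\tau\subset U$ be a set such that the functions $e_v$, $v\in\tau$, agree almost everywhere on $U\setminus A_\tau$. Then for $0<\rho\le R\le1$ there is a $p$-sweepout of $X$ such that, for all $y$,
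\begin{align*}
\Per(f_y;X)\le{}&\max_v\Per(e_v;U)\\
&+C\Big(\frac{\mu(B_{2R}(X\setminus U))}R+\max_\tau\frac{\mu(B_{4\rho}(A_\tau))}\rho+pR^{n-1}\Big).
\end{align*}
The case $U=\varnothing$ is allowed.
\end{lem}

\begin{proof}
Take the balls of radius $R$ centered at a maximal $R$-separated subset of $B_R(X\setminus U)$, and call them \emph{coarse}. Take the balls of radius $\rho$ centered at a maximal $\rho$-separated subset of $X$, and call them \emph{fine}. Each family has bounded overlap. List all the balls as $B_i=B_{r_i}(x_i)$, $1\le i\le M$, with the coarse ones first. The cells $c_i=B_i\setminus\bigcup_{j<i}B_j$ partition $X$, and the fine cells lie in a compact subset of $U$. Define $\eta:X\to[0,1)$ by
$$\eta:=\frac1M\Big(i-1+\frac{d(x_i,\cdot)}{r_i}\Big)\quad\text{on }c_i.$$
Its level sets are $\mu$-null.

Call a cell \emph{$\tau$-bad} if it is coarse, or if the functions $e_v$, $v\in\tau$, do not all agree almost everywhere on it. This property is unchanged under $\tau\mapsto-\tau$, and it persists when $\tau$ is enlarged. Choose signs $s_\tau=-s_{-\tau}\in\{\pm1\}$. Let $f_\tau$ equal $s_\tau$ on the $\tau$-bad cells, and equal the common value of the $e_v$, $v\in\tau$, on the other cells.

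Let $y$ lie in the simplex $\tau_0\subset\dots\subset\tau_k$ of the barycentric subdivision, with barycentric coordinates $t_0,\dots,t_k$. Put
$$f_y:=f_{\tau_i}\quad\text{on }\{t_0+\dots+t_{i-1}\le\eta<t_0+\dots+t_i\}.$$
This defines an odd continuous map $Y\to\cS(X)$.

To estimate the perimeter, note that each of the $k\le p$ dividing values of $\eta$ cuts at most one cell $c_i$, along a ball concentric with $B_i$. Let $\mathcal F$ consist of these cutting balls, all coarse balls, and all fine balls which meet the ball of some $\tau_k$-bad fine cell. The fine balls in the last group lie in $B_{4\rho}(A_{\tau_k})$. By \eqref{ballper}, bounded overlap and Theorem \ref{ahlfors}, the sum $\sum_{B\in\mathcal F}|D1_B|(X)$ is at most the error term in the statement.

Fix a vertex $v\in\tau_0$. By construction, $f_y=\chi e_v+\chi'$, where $\chi\in\{0,1\}$ and $\chi'\in\{0,\pm1\}$ are functions of the indicators $1_B$, $B\in\mathcal F$, and $\chi$ has compact support in $U$. Write $\chi$ and $\chi'$ as multilinear polynomials in these indicators. Their partial derivatives on the unit cube are bounded by $2$, so each has total variation at most $2\sum_{B\in\mathcal F}|D1_B|(X)$. The Leibniz inequality
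$$|Df_y|(X)\le|De_v|(U)+|D\chi|(X)+|D\chi'|(X)$$
completes the proof.
\end{proof}

Let $Q=(0,1)^n$, and put
$$a:=\sup_{q\ge1}\omega_q(Q)\,q^{-1/n}.$$
Lemma \ref{glue}, applied to the closed cube with $U=\varnothing$ and $\rho=R=p^{-1/n}$, shows that $a<\infty$. The relative isoperimetric inequality shows that $a\ge\omega_1(Q)>0$. We will prove \eqref{weyl} with $a$ in place of $a_n$, and then identify the two constants.

\subsection{The lower bound}

We begin with the Euclidean ball. Fix $q$ and put $\ell=(qb_n/p)^{1/n}$. The number $M$ of cubes of the grid $\ell\mathbb Z^n$ contained in $B^n$ satisfies $Mq\le p$, and $M\ell^n\to b_n$ as $p\to\infty$. By Lemma \ref{LS}, $\omega_p(B^n)\ge M\ell^{n-1}\omega_q(Q)$. Letting $p\to\infty$ and taking the supremum over $q$, we get
\begin{equation}\label{ball}
\liminf_{p\to\infty}\omega_p(B^n)\,p^{-1/n}\ge a\,b_n^{\frac{n-1}n}.
\end{equation}

The following lemma is our counterpart of local spectral convergence.

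\begin{lem}\label{local}
For almost every $x\in X$ and every $q\ge1$,
$$\liminf_{r\to0}\frac{\omega_q(B_r(x))}{\nu(B_r(x))^{\frac{n-1}n}}\ge\frac{\omega_q(B^n)}{b_n^{\frac{n-1}n}}.$$
\end{lem}

\begin{proof}
By Lebesgue differentiation, for almost every $x\in\mathcal R$,
\begin{equation}\label{nudensity}
\lim_{r\to0}\frac{\nu(B_r(x))}{b_n\,\theta(x)^{\frac n{n-1}}\,r^n}=1.
\end{equation}
Let $r_j\to0$. Realize the convergence in Theorem \ref{structure}(i) inside one proper metric space $Z$, and denote the rescaled unit balls and measures by $B^{(j)}$ and $\mu_j$. It suffices to prove the following: if $\ind\cK_L(B^{(j)})\ge q$ for all $j$, then $\cK:=\cK_L(B^n)$ has index at least $q$.

Let $\delta$ be given by (I3) for $\cK$. Since $\cK$ is compact, there are finitely many $\chi_i\in L^\infty(B^n)$ and $\varphi_i\in C_c(Z)$, the latter supported in the open unit ball, such that
$$\Pi e:=\sum_i\chi_i\int\varphi_i\,e\dd\mathscr L^n$$
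satisfies $\|\Pi e-e\|_1<\delta/2$ on $\cK$. Define odd continuous maps $\Pi_j:\cK_L(B^{(j)})\to L^1(B^n)$ by the same formula, with $\mu_j$ in place of $\mathscr L^n$.

We now use compactness and lower semicontinuity for $BV$ functions on converging $RCD$ spaces \cite[\S3]{abs19}, after multiplying by Lipschitz cutoffs. They show that any sequence $e_j\in\cK_L(B^{(j)})$ has a subsequence converging locally strongly in $L^1$ to some $e\in\cK$. Along this subsequence, $\Pi_je_j\to\Pi e$. Hence, for large $j$, the image of $\Pi_j$ lies in the $\delta$-neighborhood of $\cK$. We conclude by (I1).
\end{proof}

\begin{prop}\label{lower}
$\liminf_{p\to\infty}\omega_p(X)\,p^{-1/n}\ge a$.
\end{prop}

\begin{proof}
Fix $\varepsilon\in(0,1/3)$ and an integer $J>2^{n+1}/\varepsilon$. By \eqref{ball}, there is $q_0\ge1/\varepsilon$ such that $\omega_q(B^n)>(1-\varepsilon)a\,q^{1/n}b_n^{(n-1)/n}$ for $q\ge q_0$. Choose $\theta_0>0$ with $\nu(\{\theta<\theta_0\})<\varepsilon/2$. Then choose $\Lambda$ and $q_1$ with
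$$(1-\varepsilon)\,b_n\theta_0^{\frac n{n-1}}(\Lambda\varepsilon^J)^n\ge q_0,\qquad q_1\ge2b_n\big(\sup_{\mathcal R}\theta\big)^{\frac n{n-1}}\Lambda^n.$$
Let $F_0$ be the set of $x\in\mathcal R$ with $\theta(x)\ge\theta_0$ such that, for all $r\le r_*$, the ratio in \eqref{nudensity} lies within $\varepsilon$ of $1$ and
$$\omega_q(B_r(x))\ge(1-\varepsilon)\,a\,q^{1/n}\,\nu(B_r(x))^{\frac{n-1}n},\qquad q_0\le q\le q_1.$$
By Lemma \ref{local}, we can fix $r_*>0$ so that $F_0$ has outer measure $\nu^*(F_0)>1-\varepsilon$.

Let $p$ be large and put $r_j=\Lambda\varepsilon^jp^{-1/n}$. For $j=0,\dots,J-1$, choose a maximal disjoint family $\mathcal B_j$ of balls of radius $r_j$ centered in $F_j$, and put
$$F_{j+1}:=F_j\setminus\bigcup_{B\in\mathcal B_j}(1+\varepsilon)B.$$
The balls of $\mathcal B=\bigcup_j\mathcal B_j$ are pairwise disjoint. The doubles of the balls in $\mathcal B_j$ cover $F_j\supset F_J$, so $\mathcal B_j$ has total $\nu$-measure at least $2^{-n-1}\nu^*(F_J)$. By the choice of $J$, this forces $\nu^*(F_J)<\varepsilon$. Consequently
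$$\sum_{B\in\mathcal B}\nu(B)\ge\frac{1-\varepsilon}{(1+\varepsilon)^{n+1}}\sum_{B\in\mathcal B}\nu\big((1+\varepsilon)B\big)\ge1-C\varepsilon.$$

The integers $q_B=\lfloor p\,\nu(B)\rfloor$ lie in $[q_0,q_1]$, satisfy $q_B\ge(1-\varepsilon)p\,\nu(B)$, and have sum at most $p$. Lemma \ref{LS} gives
$$\omega_p(X)\ge\sum_{B\in\mathcal B}\omega_{q_B}(B)\ge(1-\varepsilon)^2\,a\,p^{1/n}\sum_{B\in\mathcal B}\nu(B).$$
Let $p\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{Discrete sweepouts of the cube}

For a Radon measure $\sigma$ on $\R^n$, write $\sigma_\rho(A):=\rho^{n-1}\sigma(A/\rho)$. In this subsection, constants $C$ depend only on $n$. The essential point of the next result is that $\sigma$ does not depend on $p$.

\begin{prop}\label{discrete}
Let $Q'\Subset Q$ be an open cube and let $\varepsilon\in(0,1)$. There is a $\mathbb Z^n$-periodic Radon measure $\sigma$ with the following property. For all large $p$, with $\rho=\varepsilon p^{-1/n}$, there are a $p$-complex $Y$ and an odd map $v\mapsto e_v\in\cS(Q')$ on its vertices such that:
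\begin{itemize}
\item[(a)] $\Per(e_v;Q')\le(a+C\varepsilon)p^{1/n}$;
\item[(b)] $\Per(e_v;\cdot)\le\sigma_\rho$ as measures on $Q'$;
\item[(c)] for each simplex $\tau$, the functions $e_v$, $v\in\tau$, agree almost everywhere outside a union $E_\tau$ of at most $Cp$ balls of radius $\rho$.
\end{itemize}
\end{prop}

\begin{proof}
Apply Lemma \ref{replace} with $\delta=\varepsilon^2$ to get $\mathcal D$, $\delta_0$ and the map $\mathsf r$. Let $\sigma$ be the sum of the translates, by the lattice $n^{-1}\mathbb Z^n$, of the measure
$$\mathscr H^{n-1}|_{\partial B^n}+\sum_{e\in\mathcal D}\Per(e;\,\cdot\cap B^n).$$
Consider the open balls of radius $\rho$ which are centered in $\rho n^{-1}\mathbb Z^n$ and have closure in $Q$. They cover $Q'$ when $p$ is large. Divide them into $(3n)^n$ classes, each consisting of balls with disjoint closures. Let $\Omega_j$ be the union of the balls in the first $j$ classes.

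By induction on $j$, we construct a $p$-complex $Y_j$ and an odd map $v\mapsto e_v\in\cS(Q)$ on its vertices such that:
\begin{itemize}
\item[(a$_j$)] $\Per(e_v;Q)\le(a+C\varepsilon)p^{1/n}$;
\item[(b$_j$)] $\Per(e_v;\cdot)\le\sigma_\rho$ on $\Omega_j$;
\item[(c$_j$)] for each simplex $\tau$ there is a union $E_\tau$ of at most $jp$ of our balls such that, for $v,v'\in\tau$,
$$e_v=e_{v'}\text{ a.e. on }\Omega_j\setminus E_\tau,\qquad\|e_v-e_{v'}\|_{L^1(Q\setminus E_\tau)}<\delta_0\rho^n.$$
\end{itemize}
The last stage proves the proposition.

\emph{The case $j=0$.} The compact set $\cK=\cK_L(Q)$, with $L=(a+\varepsilon)p^{1/n}$, has index at least $p$. Cover it by a finite symmetric family of open $L^1$-balls of radius $\frac12\min\{1,\delta_0\rho^n\}$, with centers $e_v\in\cK$. The nerve of this family carries a free involution, and a symmetric partition of unity gives an odd map from $\cK$ to the nerve. So the nerve has index at least $p$. Restriction to the $p$-skeleton is injective on cohomology in degree $p$. Hence the $p$-skeleton $Y_0$ of the nerve is a $p$-complex, and it has the required properties with $E_\tau=\varnothing$.

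\emph{From $j$ to $j+1$.} Let $B_1,\dots,B_M$ be the balls of the next class, and let $\mathsf r_b$ be the map $\mathsf r$ transferred to $B_b$ by translation and scaling.

Order the pairs $\{v,-v\}$ of vertices of $Y_j$. This orders the vertices of every simplex, compatibly with the involution. Let $y$ lie in a simplex $v_0<\dots<v_k$ with barycentric coordinates $t_i$. For $s\in(0,1]$, put
$$v(y,s):=v_i\quad\text{if}\quad t_0+\dots+t_{i-1}<s\le t_0+\dots+t_i.$$
Let $Y_{j+1}$ be an iterated barycentric subdivision of $Y_j$, so fine that each partial sum varies by less than $1/M$ on each new simplex. For a vertex $y$ of $Y_{j+1}$, define
$$e'_y:=\begin{cases}\mathsf r_b\big(e_{v(y,b/M)}|_{B_b}\big)&\text{on }B_b,\quad1\le b\le M,\\ e_{v(y,1)}&\text{elsewhere in }Q.\end{cases}$$
This assignment is odd. It satisfies (b$_{j+1}$) by the definition of $\sigma$.

Let $\tau'$ be a new simplex, contained in the old simplex $\tau$. There are at most $p$ partial sums other than the total sum, and the range of each of them on $\tau'$ contains at most one number $b/M$. So $v(\cdot,b/M)$ is constant on $\tau'$ for all but at most $p$ indices $b$. Adding the corresponding balls to $E_\tau$ gives (c$_{j+1}$).

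Finally, let $y$ be a new vertex lying in $\tau$, and compare $e'_y$ with $e_{v(y,1)}$. If $B_b$ does not meet $E_\tau$, then (c$_j$) and Lemma \ref{replace} show that the replacement in $B_b$ increases the perimeter by at most $\varepsilon^2\rho^{n-1}$. At most $Cp$ of the balls $B_b$ meet $E_\tau$, and for each of these the increase is at most $C\rho^{n-1}$. Since $M\le C\rho^{-n}$, the total increase is at most
$$C\big(\varepsilon^2\rho^{-1}+p\rho^{n-1}\big)=C\big(\varepsilon+\varepsilon^{n-1}\big)p^{1/n}.$$
As $n\ge2$, this proves (a$_{j+1}$).
\end{proof}

\subsection{The upper bound}

We first map most of $X$ into the cube. The scaling of the map is chosen so that perimeters are almost preserved.

\begin{lem}\label{chart}
For every $\kappa\in(0,1)$ there are a compact set $F\subset X$ with $\mu(X\setminus F)<\kappa^2$, a Lipschitz map $u:X\to\R^n$ with $u(F)\subset Q$, and a constant $C_\kappa$, such that
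$$u_\#\big((\lip u)\,\mu|_F\big)\le(1+\kappa)\mathscr L^n,\qquad u_\#(\mu|_F)\le C_\kappa\mathscr L^n.$$
\end{lem}

\begin{proof}
Let $(1+\gamma)^{3n+1}=1+\kappa$. By Theorem \ref{structure}, there are finitely many disjoint compact sets $F_i\subset\mathcal R$, covering $X$ up to measure less than $\kappa^2/2$, together with $(1+\gamma)$-bi-Lipschitz maps $\varphi_i:F_i\to\R^n$ and numbers $\theta_i>0$ such that $\theta_i\le\theta\le(1+\gamma)\theta_i$ on $F_i$. Put $u_i=(1+\gamma)^{-2}\theta_i^{1/(n-1)}\varphi_i$. Then
$$\sum_i\mathscr L^n(u_i(F_i))\le(1+\gamma)^{-n}\nu(X)<1.$$

For a large integer $M$, count for each $i$ the closed cubes of the grid $M^{-1}\mathbb Z^n$ that meet the compact set $u_i(F_i)$. The total over all $i$ is less than $M^n$. Translate these cubes to distinct grid cubes in $\overline Q$. Remove from each $F_i$ the preimage of a thin open neighborhood of the grid hyperplanes, losing measure less than $\kappa^2/2$ in all. On the remaining compact set $F$, the translated maps form one injective Lipschitz map into $Q$. Extend it to a Lipschitz map $u$ on $X$.

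Since $\mu$ is doubling, $\lip u=\lip(u|_F)$ at the density points of $F$. Thus $\lip u\le\theta_i^{1/(n-1)}$ almost everywhere on $F\cap F_i$. The measure $u_\#(\mu|_{F\cap F_i})$ has density at most $(1+\gamma)^{3n+1}\theta_i^{-1/(n-1)}$, and the sets $u(F\cap F_i)$ are disjoint. Both estimates follow.
\end{proof}

\begin{prop}\label{upper}
There are $p$-sweepouts of $X$ with
$$\sup_y\Per(f_y;X)\le(a+o(1))\,p^{1/n}\qquad\text{as }p\to\infty.$$
\end{prop}

\begin{proof}
Fix $\kappa\in(0,1)$ and take $F$, $u$, $C_\kappa$ from Lemma \ref{chart}. Choose an open cube $Q'$ with $u(F)\subset Q'\Subset Q$. Choose $\varepsilon\in(0,\kappa)$ with $C_\kappa\varepsilon\le\kappa$, and take $\sigma$ from Proposition \ref{discrete}. Then choose open sets $F\subset U\Subset U^+$ with $u(\overline U)\subset Q'$ and
\begin{equation}\label{small}
\mu(U^+\setminus F)\,\big(1+\Lip(u)\,\sigma([0,1)^n)\big)<\varepsilon^2.
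\end{equation}
None of these choices depends on $p$.

Now let $p$ be large and $\rho=\varepsilon p^{-1/n}$. Take $Y$, $e_v$ and $E_\tau$ from Proposition \ref{discrete}, with Borel representatives chosen so that $e_{-v}=-e_v$. For $z\in Z:=(0,\rho)^n$, define
$$e_v^z(x):=e_v(u(x)+z),\qquad x\in U.$$

\emph{Step 1: one translation works for all vertices.} Let $\varphi\in C_c(Z)$ be nonnegative, and let $e_{v,k}$ be mollifications of $e_v$. Then
$$\big|D\big(e_{v,k}(u+z)\big)\big|(U)\le\int_U|\nabla e_{v,k}|(u+z)\,\lip u\du.$$
By Fubini's theorem, along a subsequence we have $e_{v,k}(u+z)\to e^z_v$ in $L^1(U)$ for almost every $z$. Multiply the inequality by $\varphi(z)$ and integrate. Lower semicontinuity and Fatou's lemma give
$$\int_Z\varphi(z)\Per(e^z_v;U)\dd z\le\int_U\lip u(x)\int_{Q'}\varphi(w-u(x))\,\Per(e_v;{\rm d}w)\du(x).$$
By Lemma \ref{chart}, the integral over $x\in F$ is at most $(1+\kappa)\Per(e_v;Q')\int\varphi\dd z$. By Proposition \ref{discrete}(b), the integral over $x\in U\setminus F$ is at most $\int\varphi\dd\beta$, where
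$$\beta(A):=\Lip(u)\int_{U\setminus F}\sigma_\rho\big(u(x)+A\big)\du(x),\qquad A\subset Z.$$
The measure $\beta$ does not depend on $v$. By periodicity and \eqref{small}, $\beta(Z)<\varepsilon^2\rho^{n-1}$.

Let $\beta'$ be the density of the absolutely continuous part of $\beta$. For almost every $z$ and all vertices $v$, we have shown that
$$\Per(e_v^z;U)\le(1+\kappa)\Per(e_v;Q')+\beta'(z).$$
Moreover, $\beta'\le\varepsilon^2/\rho=\varepsilon p^{1/n}$ on a set of positive measure. So we can fix $z$ with
\begin{equation}\label{transplant}
\max_v\Per(e^z_v;U)\le(a+C\kappa)\,p^{1/n}.
\end{equation}
By Fubini's theorem again, we may also require that for every $\tau$ the functions $e^z_v$, $v\in\tau$, agree $\mu$-almost everywhere outside $A_\tau:=U\cap u^{-1}(E_\tau-z)$.

\emph{Step 2: the exceptional sets.} For large $p$, the set $B_{4\rho}(A_\tau)$ lies in $U^+$. Its image under $u$ lies in a union of $Cp$ balls of radius $(1+4\Lip(u))\rho$. We may assume that $C_\kappa$ was enlarged at the outset to absorb the factor $(1+4\Lip(u))^n$, since this factor was fixed before $\varepsilon$. Then Lemma \ref{chart} and \eqref{small} give
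$$\frac{\mu(B_{4\rho}(A_\tau))}\rho\le\frac{\varepsilon^2+CC_\kappa\varepsilon^n}{\rho}\le C\kappa\,p^{1/n}.$$
Put $R=\kappa p^{-1/n}$. For large $p$ we have $B_{2R}(X\setminus U)\subset X\setminus F$, and so
$$\frac{\mu(B_{2R}(X\setminus U))}R+pR^{n-1}\le(\kappa+\kappa^{n-1})\,p^{1/n}.$$
By \eqref{transplant} and Lemma \ref{glue}, for all large $p$ there is a $p$-sweepout whose perimeters are at most $(a+C\kappa)p^{1/n}$. Here $C$ does not depend on $\kappa$, and $\kappa$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{lower} and \ref{upper} prove \eqref{weyl} with $a$ in place of $a_n$. The right side is finite by Theorem \ref{ahlfors}.

To see that $a=a_n$, let $X$ be a flat torus of volume one, and let $\omega_p'$ denote its widths in the sense of \cite{lmn18}. These are defined with flat-continuous families of boundaries mod $2$ which are parametrized by finite complexes, detect $\xi^p$, and have no concentration of mass. Every such family lifts to an odd continuous map from a double cover of its domain into $\cS(X)$. Hence $\omega_p(X)\le\omega_p'$.

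Conversely, consider a sweepout from Proposition \ref{upper}. By the proof of Lemma \ref{glue}, its perimeter measures are bounded by a fixed finite atomless measure plus a constant multiple of the area measures of at most $p$ round spheres. So it has no concentration of mass, and $\omega_p'\le(a+o(1))p^{1/n}$. Comparing with \eqref{smooth}, we get $a=a_n$.
\end{proof}

\appendix
\section{A replacement lemma in a Euclidean ball}

Write $B=B^n$ and $L_0=\mathscr H^{n-1}(\partial B)$. Suppose that a $\pm1$-valued $BV$ function $e$, defined near $\overline B$, is replaced inside $B$ by $e_0\in\cK_{L_0}(B)$. By the gluing formula for $BV$ functions, its perimeter increases by at most
$$\mathsf c(e,e_0):=\Per(e_0;B)-\Per(e;B)+\frac12\int_{\partial B}|e-e_0|\dd\mathscr H^{n-1},$$
where the traces are taken from inside $B$. We always have $\mathsf c(e,e_0)\le2L_0$. The next lemma rests on the classical lower semicontinuity of perimeter with a boundary term; see \cite{mod87}.

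\begin{lem}\label{replace}
For every $\delta>0$ there are a finite symmetric set $\mathcal D\subset\cK_{L_0}(B)$, a number $\delta_0>0$ and an odd map $\mathsf r:\cS(B)\to\mathcal D$ with the following property. If $e,e'\in\cS(B)$ satisfy $\Per(e;B)<\infty$ and $\|e-e'\|_1<\delta_0$, then $\mathsf c(e,\mathsf r(e'))\le\delta$.
\end{lem}

\begin{proof}
For $t\in(0,1/2)$, let $B'=B_{1-t}(0)$ and $S=B\setminus B'$. Let $\zeta:[0,1]\to[0,1]$ be smooth, with $\zeta=0$ on $[0,1-t]$, $\zeta(1)=1$ and $|\zeta'|\le2/t$. The Gauss--Green formula for the field $|e-e_0|\,\zeta(|x|)\,x/|x|$ gives
$$\frac12\int_{\partial B}|e-e_0|\dd\mathscr H^{n-1}\le\Per(e;S)+\Per(e_0;S)+\frac Ct\|e-e_0\|_1.$$
Hence
$$\mathsf c(e,e_0)\le\Per(e_0;B')-\Per(e;B')+2\Per(e_0;S)+\frac Ct\|e-e_0\|_1.$$
Given $e_0\in\cK:=\cK_{L_0}(B)$, choose $t$ with $\Per(e_0;S)<\delta/4$. By lower semicontinuity of the perimeter in $B'$, there is $r(e_0)>0$ such that $\mathsf c(e,e_0)\le\delta$ whenever $\|e-e_0\|_1<3r(e_0)$. We may take $r(-e_0)=r(e_0)$.

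By compactness, there is a finite symmetric set $\mathcal D\subset\cK$, containing the constants $\pm1$, such that the $L^1$-balls of radius $r(e_0)$ around the points $e_0\in\mathcal D$ cover $\cK$. Put $\delta_0=\min_{\mathcal D}r$.

If $e'$ has distance less than $\delta_0$ from $\cK$, let $\mathsf r(e')$ be an element $e_0\in\mathcal D$ with $\|e'-e_0\|_1<2r(e_0)$. Then $\|e-e_0\|_1<3r(e_0)$, so $\mathsf c(e,e_0)\le\delta$. Otherwise, let $\mathsf r(e')$ be one of the two constants. In that case $e\notin\cK$, and so $\mathsf c(e,\mathsf r(e'))\le L_0-\Per(e;B)<0$. We make this choice for one member of each pair $\{e',-e'\}$ and extend it by oddness.
\end{proof}

\end{document}
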